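# Infinite statistics in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct irreducible Doplicher–Haag–Roberts (DHR) sectors with infinite statistics and positive energy in four-dimensional Minkowski space. The underlying net is conformally covariant and satisfies Haag duality, nuclearity and the split property. The same example shows that the split property of the observables does not pass to the Doplicher–Roberts field net. In the opposite direction, we prove that a stress tensor with a linear energy bound and mild infrared regularity excludes infinite statistics. No mass gap or particle structure is assumed.

## 1. The problem and the results

An irreducible DHR sector has a statistics parameter $\lambda\in\{0,\pm1,\pm\frac12,\dots\}$ [DHR2]. The case $\lambda=0$ is called *infinite statistics*. Such a sector has no conjugate and is not described by the compact gauge group of [DR2].

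Ruzzi [Ru] showed that, when the local algebras are properly infinite, the sectors with conjugates are exactly the homogeneous sectors with finite statistics. This leaves a question that goes back to 1971: in four dimensions, is finite statistics a restriction at all? See [Do2] for a survey.

To my knowledge, the best previous results are the following.

* Statistics is finite for massive one-particle representations, which have an isolated mass shell [Fr1, BF].
* Statistics is finite if a left inverse yields a state in a positive energy representation [DHR3].
* Infinite statistics occurs for chiral conformal nets [Fr2, Ca, LX].
* No example was known in four dimensions [CC]. The absence of infinite statistics is a hypothesis in [CDR]. In [CC] it is assumed together with countability of the set of sectors.

A related open question is whether the split property of the observables implies that of the field net [DP, CC]. This holds for finite abelian gauge groups [Do1], and under nuclearity together with restrictions on the charged sectors [BD].

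Write $D_r=\{|x^0|+|\mathbf x|<r\}$.

**Theorem A.** *There is a net $\mathfrak A$ on four-dimensional Minkowski space with the following properties.*

1. *It acts on a separable Hilbert space, is conformally covariant with positive energy and a unique vacuum, and satisfies Haag duality and the split property. For $0<\beta\le r$, the map $A\mapsto e^{-\beta H}A\Omega$ on $\mathfrak A(D_r)$ has nuclear norm at most $\exp(C(r/\beta)^7)$.*
2. *It has continuum many inequivalent irreducible DHR representations with infinite statistics. Each is translation covariant, with spectrum in the closed forward light cone.*
3. *No inclusion of double cone algebras of its Doplicher–Roberts field net is split.*

Thus phase space conditions on the observables do not exclude infinite statistics. Local generation of the translations does.

**Theorem B.** *Suppose that a net as in Section 2 has a regular stress tensor (Definition 2). Then:*

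1. *Every DHR representation is translation covariant and is a direct sum of irreducible representations with finite statistics.*
2. *There are at most countably many sectors.*

All hypotheses of Theorem B concern the vacuum representation.

The sectors constructed for Theorem A are not Lorentz covariant (Section 3.6). I do not decide whether a net without a regular stress tensor can have an irreducible Poincaré covariant sector with infinite statistics.

## 2. Setting

A *net* is an isotonous family of von Neumann algebras $\mathfrak A(O)$, indexed by double cones and acting irreducibly on a separable Hilbert space $\mathcal H_0$. We assume:

* covariance under $U(x)=\exp(i\sum x^\mu P_\mu)$, with $|\mathbf P|\le P_0=H$;
* a unique invariant unit vector $\Omega$, up to a phase;
* Haag duality, $\mathfrak A(O')'=\mathfrak A(O)$;
* Borchers' property B, so that subrepresentations and finite direct sums of DHR representations are DHR.

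Put $\alpha_x=\operatorname{Ad}U(x)$ and $\omega_0=\langle\Omega,\cdot\,\Omega\rangle$. For a representation $\pi$ of the quasilocal algebra $\mathfrak A$, set
$$X(O)=\{v\in B(\mathcal H_0,\mathcal H_\pi): vA=\pi(A)v\ \text{ for all }A\in\mathfrak A(O')\}.$$
The representation is *DHR* if every $X(O)$ contains a unitary $v$. In that case $\pi$ is locally normal, $X(O)=v\,\mathfrak A(O)$, and $\rho=v^*\pi(\cdot)v$ is an endomorphism localized in $O$.

We use three facts from [DHR2].

**(D1)** Intertwiners satisfy $S\times T=T\times S$ if their sources are localized in mutually spacelike double cones and their targets are too. Here $S\times T=S\rho(T)$, where $\rho$ is the source of $S$.

**(D2)** If a unitary $z$ transports $\rho$ to a spacelike double cone, the statistics operator is $\varepsilon=z^*\rho(z)$. It is a self-adjoint unitary commuting with $\rho^2(\mathfrak A)$, and $\varepsilon\rho(p)\varepsilon=p$ for $p\in\rho(\mathfrak A)'$. The operators $\rho^j(\varepsilon)$ generate representations $\varepsilon^{(n)}_\rho$ of the permutation groups $S_n$.

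**(D3)** A *left inverse* is a unital positive map $\phi:\mathfrak A\to\mathfrak A$ with $\phi(\rho(A)B\rho(C))=A\phi(B)C$. If $\rho$ is irreducible, then $\phi(\varepsilon)=\lambda1$ for every left inverse. Moreover, $\lambda=0$ exactly when $\varepsilon^{(n)}_\rho$ contains every irreducible representation of $S_n$, for every $n$.

## 3. Proof of Theorem A

For large $N$, a particle in the vector representation of $O(N)$ is almost invisible to invariant observables outside a given double cone, whatever its wave function. We use this to put infinitely many soft charged particles into one exactly localizable sector. Letting their helicities grow keeps the phase space of the observables small.

### 3.1 Free fields

For an integer $h\ge1$, let $K=K_h$ be the one-particle space of the free massless field strength of helicities $\pm h$. Let $K(O)$ be its real local subspaces. The following facts are known [Hi, LMPR]:

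* the theory is conformally covariant and Haag dual;
* $K(O)+iK(O)$ is dense in $K$;
* the conformal Hamiltonian $L_0$ on $K$ has the integer eigenvalues $m>h$, with multiplicities $2(m^2-h^2)$.

Conformal covariance alone gives duality only on the Einstein cylinder [BGL], so we recall why it also holds in Minkowski space. After mapping spatial infinity to the origin, we must show that the $K(O)$ with $O\subset D_1$ spacelike to $0$ span a dense subspace of $K(D_1)$.

A vector symplectically orthogonal to these subspaces defines a classical solution. Its Cauchy data are divergence-free symmetric tensors of rank $h$. They lie in the Sobolev space $H^{1/2-h}$ and vanish on the punctured unit ball. On the ball they therefore equal $q(\partial)\delta$ with $\deg q<h$.

View the degree $n$ part of $q$ as a polynomial $q_n(p,z)$ of bidegree $(n,h)$. The divergence condition says that $p\cdot\partial_z$ annihilates $q_n$. If nonzero, $q_n$ would be a highest weight vector of weight $n-h<0$ in a finite-dimensional $\mathfrak{sl}_2$-module, which is impossible. So the solution vanishes in $D_1$, as required.

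Now take $N\ge2$ copies of the field, acting on the Fock space over $K\otimes\mathbb C^N$. Let $\mathfrak A_{h,N}$ be the net of $O(N)$-invariant operators. The theory of fixed point nets [DHR1, DR1] gives two facts.

* The representation $\pi^0$ on the space $\mathcal H^0$ of invariant vectors is irreducible and Haag dual.
* The isotypic subspace of the vector representation is $\mathbb C^N\otimes\mathcal H^1$. The observables act on $\mathcal H^1$ by an irreducible DHR representation $\pi^1$. Its permutation representations are multiples of the natural ones on $(\mathbb C^N)^{\otimes n}$.

Define an isometry $\xi:K\to\mathcal H^1$ by $a_1^*(f)\Omega=e_1\otimes\xi(f)$. It intertwines the Poincaré representations.

### 3.2 Hiding a particle

**Lemma 1.** *Fix $h$, a unit vector $f\in K_h$, a double cone $O$ and $\delta>0$. For all sufficiently large $N$ there is a unitary $V:\mathcal H^0\to\mathcal H^1$ that intertwines $\pi^0$ and $\pi^1$ on $\mathfrak A_{h,N}(O')$ and satisfies $\|V\Omega-\xi(f)\|<\delta$.*

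*Proof.* Let $\omega_f$ be the state given by $\xi(f)$. Let $\delta_N$ be the norm of $\omega_f-\omega_0$ on $\mathfrak A_{h,N}(O')$. We first show that $\delta_N\to0$.

We have $\|\omega_f-\omega_g\|\le2\|f-g\|$ for unit vectors, uniformly in $N$. So we may assume that $f=f_1+if_2$ with $f_1,f_2\in K(O)$. Put $\tilde f=f_1-if_2$ and
$$\varphi_j(g)=a_j^*(g)+a_j(g),\qquad \psi_j=\varphi_j(f_1)+i\varphi_j(f_2)=a_j^*(f)+a_j(\tilde f).$$
Any $A\in\mathfrak A_{h,N}(O')$ commutes with $O(N)$, $\varphi_j(f_1)$ and $\varphi_j(f_2)$. Hence, for every $j$,
$$\omega_f(A)=\langle\psi_j\Omega,A\psi_j\Omega\rangle=\langle\psi_j^*\psi_j\Omega,A\Omega\rangle=\omega_0(A)+\langle a_j^*(\tilde f)a_j^*(f)\Omega,A\Omega\rangle .$$
The vectors $a_j^*(\tilde f)a_j^*(f)\Omega$ are mutually orthogonal and have norm at most $\sqrt2\|\tilde f\|$. Averaging over $j$ gives
$$\delta_N\le\sqrt{2/N}\,\|\tilde f\|.$$

Return to a general $f$. Choose any unitary intertwiner $V_0$ for $\mathfrak A_{h,N}(O')$. Put $\eta=V_0^*\xi(f)$ and $M=\pi^0(\mathfrak A_{h,N}(O'))''$. The vector $\Omega$ is cyclic and separating for $M$.

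Let $\zeta$ be the vector in the natural cone of $(M,\Omega)$ that gives the same state on $M$ as $\eta$. The Araki–Powers–Størmer inequality gives $\|\zeta-\Omega\|^2\le\delta_N$. There is a partial isometry $w\in M'$ with $w^*\eta=\zeta$, so
$$\operatorname{Re}\langle\eta,w\Omega\rangle\ge1-\delta_N/2 .$$
The unit ball of $M'$ is the closed convex hull of its unitaries. So once $\delta_N<\delta^2$, some unitary $u\in M'$ satisfies $\|u\Omega-\eta\|<\delta$. Take $V=V_0u$. ∎

### 3.3 The net: proof of A(1)

Choose double cones $O^{(1)},O^{(2)},\dots$ such that every double cone contains one of them. For each $k\ge1$, choose orthonormal vectors $f_k^0,f_k^1\in K_k$ with energy support in $[0,2^{-k}]$.

By Lemma 1 we can choose $N_k>k$ and unitaries $V^{i}_{k,j}:\mathcal H^0_k\to\mathcal H^1_k$ intertwining $\mathfrak A_{k,N_k}(O^{(j)\prime})$, such that
$$\|V^i_{k,j}\Omega_k-\xi(f^i_k)\|\le2^{-k}\qquad(i=0,1;\ j\le k).\tag{1}$$
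For $j>k$, choose arbitrary unitary intertwiners. Let $\mathfrak A_k$ denote $\mathfrak A_{k,N_k}$ in its vacuum representation, and define
$$\mathcal H_0=\bigotimes_k(\mathcal H_k^0,\Omega_k),\qquad \mathfrak A(O)=\overline{\bigotimes_k}\ \mathfrak A_k(O).$$

Conformal covariance, positivity of the energy, irreducibility and uniqueness of the vacuum pass to the tensor product. So does Haag duality, by the commutation theorem for tensor products.

The double cones with vertices on the time axis form a local Möbius covariant net with conformal Hamiltonian $L_0$, as in [LMPR]. In particular the local algebras are type III factors, so property B holds.

We now bound $\operatorname{Tr}e^{-sL_0}$ independently of the $N_k$. On $K_k$ this trace is
$$z_k(s)=2\sum_{m>k}(m^2-k^2)e^{-ms}\le Cs^{-3}e^{-ks/2}\qquad(s>0).$$
By the first fundamental theorem of invariant theory, the $O(N)$-invariants in the symmetric algebra over $K_k\otimes\mathbb C^N$ are generated by the quadratic ones. Hence the $L_0$-multiplicities in $\mathcal H^0_k$ are at most those in $\operatorname{Sym}(\operatorname{Sym}^2K_k)$. It follows that
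$$\log\operatorname{Tr}_{\mathcal H_0}e^{-sL_0}\le\sum_{k,n\ge1}\frac{z_k(ns)^2}{n}\le C^2\sum_{n\ge1}\frac1{n(ns)^7}=C's^{-7}.$$

Buchholz, D'Antoni and Longo [BDL, §§3–6] prove the following for Möbius covariant nets with $\operatorname{Tr}e^{-sL_0}<\infty$ for all $s>0$:

* the net is split;
* for $\beta\le r$, the map $A\mapsto e^{-\beta H}A\Omega$ on the algebra of $(-r,r)$ has nuclear norm at most $\operatorname{Tr}e^{-c(\beta/r)L_0}$, where $c>0$ is an absolute constant.

This gives the stated nuclearity bound, and the split property for $D_r\subset D_R$ with $r<R$. Up to a Poincaré transformation, every inclusion $\overline{O_1}\subset O_2$ contains such an inclusion. This proves A(1).

### 3.4 The sectors: proof of A(2)

Fix $\sigma\in\{0,1\}^{\mathbb N}$. Put $\xi_k=\xi(f_k^{\sigma_k})$ and $\mathcal H_\sigma=\bigotimes_k(\mathcal H^1_k,\xi_k)$.

**The DHR criterion.** By (1), $\sum_k\|V^{\sigma_k}_{k,j}\Omega_k-\xi_k\|<\infty$ for each $j$. Hence
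$$V_j=\bigotimes_kV^{\sigma_k}_{k,j}:\mathcal H_0\to\mathcal H_\sigma$$
is a well-defined unitary.

For $A\in\mathfrak A(O)$, choose $O^{(j)}$ spacelike to $O$ and set $\pi_\sigma(A)=V_jAV_j^*$. This map is normal, and it agrees with $\bigotimes_k\pi^1_k$ on finite elementary tensors. It is therefore independent of $j$ and compatible with inclusions of double cones. So it defines a representation of $\mathfrak A$. Since $V_j\in X(O)$ whenever $O\supset O^{(j)}$, the representation $\pi_\sigma$ is DHR.

**Irreducibility.** The algebra $\pi_\sigma(\mathfrak A)''$ contains every $B(\mathcal H^1_k)$, so it equals $B(\mathcal H_\sigma)$.

**Positive energy.** The translations $U_k$ on $\mathcal H^1_k$ satisfy
$$\|U_k(x)\xi_k-\xi_k\|\le(|x^0|+|\mathbf x|)\,2^{-k}.$$
So the partial products of $\bigotimes_kU_k(x)$ converge strongly, locally uniformly in $x$. The limit is a continuous unitary representation. By local normality it implements $\alpha_x$. Its spectrum lies in the closed forward cone, because that of every partial product does.

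**Infinite statistics.** Fix $k$ and write $\mathfrak A=\mathfrak A_k\otimes\mathfrak A^{(k)}$. Every $V_j$ factorizes accordingly. Hence so do the endomorphism
$$\rho=V_1^*\pi_\sigma(\cdot)V_1=\rho_k\otimes\rho^{(k)}$$
and its transporters $V_j^*V_1$. By (D2),
$$\varepsilon_\rho^{(n)}=\varepsilon_{\rho_k}^{(n)}\otimes\varepsilon^{(n)}_{\rho^{(k)}}.$$
Given $n$, choose $k$ with $N_k\ge n$. The first factor then contains the regular representation of $S_n$, and therefore so does the product. By (D3), $\lambda=0$.

**Inequivalence.** Every unit vector of $\mathcal H_\sigma$ is a norm limit of vectors that equal $\xi_k$ in all but finitely many factors. So every vector state $\omega$ of $\pi_\sigma$ satisfies
$$\|\omega|_{\mathfrak A_k}-\omega_{f_k^{\sigma_k}}\|\to0\qquad(k\to\infty).\tag{2}$$
On the other hand $\|\omega_{f^0_k}-\omega_{f^1_k}\|=2$, because $\pi^1_k$ is irreducible. Thus $\pi_\sigma\cong\pi_\tau$ forces $\sigma_k=\tau_k$ for all large $k$. This gives continuum many sectors and proves A(2).

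### 3.5 The field net: proof of A(3)

Let $\mathfrak F$ be the Doplicher–Roberts field net of $\mathfrak A$. Suppose that some inclusion $\mathfrak F(O)\subset\mathfrak F(\hat O)$ is split. Choose $O^{(j)}\subset O$, and choose $O^{(l)}$ spacelike to $\hat O$. The split property gives a normal state $\chi$ with
$$\chi(F'F)=\omega_0(F')\,\omega_0(F)$$
for Bose fields $F\in\mathfrak F(O^{(j)})$ and $F'\in\mathfrak F(O^{(l)})$.

Consider the sector that is $\pi_k^1$ in the $k$th factor and the vacuum in all others. It is para-Bose of order $N_k$. The unitary $u_k=(V^0_{k,l})^*V^0_{k,j}\otimes1$ transports it from $O^{(j)}$ to $O^{(l)}$.

By [DR2], the endomorphism localized in $O^{(j)}$ is implemented by Bose isometries $F_1,\dots,F_{N_k}\in\mathfrak F(O^{(j)})$ with $\sum F_iF_i^*=1$. They transform under a nontrivial irreducible representation of the gauge group, so $\omega_0(F_i)=0$. The isometries $F_i'=u_kF_i$ implement the transported endomorphism and lie in $\mathfrak F(O^{(l)})$. Therefore
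$$\chi(u_k)=\sum_i\chi(F_i'F_i^*)=0\qquad\text{for all }k.$$

But (1) gives $u_k\Omega\to\Omega$. All the $u_k$ lie in one local algebra, for which $\Omega$ is separating. So $u_k\to1$ strongly and $\chi(u_k)\to1$. This contradiction completes the proof of Theorem A. ∎

### 3.6 Lorentz symmetry is broken

Suppose that $\pi_\sigma$ were equivalent to all its Lorentz transforms. Let $\nu_k$ be the distribution on $S^2$ of the momentum direction in the state $f_k^{\sigma_k}$. By (2) and the irreducibility of $\pi_k^1$, we would have $\|\Lambda\nu_k-\nu_k\|\to0$ for every Lorentz transformation $\Lambda$.

A weak limit point of the $\nu_k$ would then be a Lorentz invariant probability measure on $S^2$. There is none, since a probability measure invariant under a boost is carried by the two fixed points of that boost.

## 4. Proof of Theorem B

As in [Fr1], we show that moving a compensating charge to infinity gives locally norm convergent states. We replace the isolated mass shell used there by two observations. The derivative of such a state is a soft matrix element of the stress tensor. Also, an operator localized in two small regions creates very little soft excitation, however far apart the regions are.

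### 4.1 Stress tensors

Call a real, smooth, compactly supported one-form $\gamma$ *$L$-admissible* if it equals $d\theta$ near the set $\{|\mathbf x|\le|x^0|+L\}$. Here $\theta$ is a smooth function of $x^0$ that equals $0$ in the far past and $1$ in the far future. An example is $f(\mathbf x)\theta'(x^0)\,dx^0$ with $f=1$ on a sufficiently large ball.

A symmetric operator $Q$ on $\operatorname{dom}H$ *commutes weakly* with $A$ if $\langle Q\eta,A\eta'\rangle=\langle\eta,AQ\eta'\rangle$ for all $\eta,\eta'\in\operatorname{dom}H$.

**Definition 2.** A *regular stress tensor* is a translation covariant family of symmetric operators $T_\mu^\nu(f)$ on $\operatorname{dom}H$, linear in $f\in C_c^\infty(\mathbb R^4,\mathbb R)$, with the four properties below. We write $T_\mu(\gamma)=\sum_\nu T^\nu_\mu(\gamma_\nu)$.

* **(T1) Energy bound and conservation.** The map $f\mapsto T^\nu_\mu(f)(1+H)^{-1}$ is continuous into $B(\mathcal H_0)$, and $T_\mu(df)=0$.
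* **(T2) Locality.** If $\operatorname{supp}f\subset O$, then $T^\nu_\mu(f)$ commutes weakly with $\mathfrak A(O)'$.
* **(T3) Generation of translations.** If $\gamma$ is $L$-admissible, then $P_\mu-T_\mu(\gamma)$ commutes weakly with $\mathfrak A(D_L)$.
* **(T4) Infrared regularity.** For some $1$-admissible $\gamma$, the $L$-admissible forms $\gamma^L_\nu(x)=L^{-1}\gamma_\nu(x/L)$ satisfy
$$\sum_{n\ge0}\|T_\mu(\gamma^{2^n})\Omega\|<\infty\qquad(\mu=0,\dots,3).$$

Condition (T4) is mild. In a dilation covariant theory where $T$ has dimension $4$, the norm $\|T_\mu(\gamma^L)\Omega\|$ equals $c/L$. If the vacuum sector has a mass gap and $\omega_0(T)=0$, it decays faster than any power of $L$.

By covariance, $[H,T(f)]=\pm iT(\partial_0f)$ is also $H$-bounded. The commutator theorem [Frö] then shows that each $Q=T_\mu(\gamma)$ is essentially self-adjoint on $\operatorname{dom}H$, and that $e^{itQ}$ preserves $\operatorname{dom}H$. With (T2) and a partition of unity, this gives
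$$e^{itQ}\in\mathfrak A(O_1)\vee\dots\vee\mathfrak A(O_m)\quad\text{if }\operatorname{supp}\gamma\subset O_1\cup\dots\cup O_m.\tag{3}$$

From now on $\pi$ is a DHR representation.

**Lemma 3.** *The translations are implemented in $\pi$ by a continuous representation $U_\pi$ with values in $\pi(\mathfrak A)''$. Put $v_x=U_\pi(x)vU(x)^*$. If $v\in X(D_r)$ and $Q=T_\mu(\gamma)$ with $\gamma$ $(r+2)$-admissible, then*
$$v_{te_\mu}=\pi(e^{itQ})\,v\,e^{-itQ}\qquad(|t|\le1).\tag{4}$$

*Proof.* Let $A\in\mathfrak A(D_{r+1})$ and $\eta,\eta'\in\operatorname{dom}H$. By (T3), the function $\langle e^{itQ}\eta,\alpha_{te_\mu}(A)e^{itQ}\eta'\rangle$ has zero derivative for $|t|\le1$. So
$$e^{itQ}Ae^{-itQ}=\alpha_{te_\mu}(A)\qquad(|t|\le 1).\tag{5}$$

We next show that the right side of (4) does not depend on $\gamma$. Let $Q'$ be a second choice. Let $Q^0$ come from an $r$-admissible form supported in $D_{r+1}$.

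Two $r$-admissible forms differ by some $df$, with $f$ compactly supported, plus a form supported in $D_r'$. By conservation, $S=Q-Q^0$ and $S'=Q'-Q^0$ therefore come from forms supported in $D_r'$.

By (5), the unitary $s(t)=e^{-itQ}e^{itQ'}$ commutes with $\mathfrak A(D_{r+1})$, hence with $Q^0$. Consequently
$$\frac{d}{dt}\langle\eta,s(t)\eta'\rangle=-i\langle S\eta,s(t)\eta'\rangle+i\langle\eta,s(t)S'\eta'\rangle .$$
It follows that $\langle e^{-itS}\eta,s(t)e^{-itS'}\eta'\rangle$ is constant, so $s(t)=e^{-itS}e^{itS'}$. By (3) and local normality, $\pi(s(t))v=vs(t)$. This proves the independence. Denote the right side of (4) by $v^t$.

Now take operators $Q_n$ coming from $L_n$-admissible forms, with $L_n\to\infty$ and $Q_n\Omega\to0$. They exist by (T4). By (5), $e^{itQ_n}A\Omega\to U(te_\mu)A\Omega$ for local $A$. So $e^{itQ_n}\to U(te_\mu)$ strongly. For unitary $v$ and large $n$,
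$$\pi(e^{itQ_n})=v^te^{itQ_n}v^*\longrightarrow v^tU(te_\mu)v^*\qquad(|t|\le1).$$
The limits define a continuous one-parameter unitary group $U_\pi(te_\mu)$. It implements $\alpha_{te_\mu}$ and does not depend on the sequence $Q_n$.

Conjugation by $U_\pi(t'e_\nu)$ only replaces the $Q_n$ by their translates, which form another sequence of the same kind. So the four groups commute. Finally,
$$v_{te_\mu}=\lim_n\pi(e^{itQ_n})ve^{-itQ_n}=v^t$$
for every $v\in X(D_r)$. ∎

### 4.2 Bilocal operators create few soft excitations

Let $\mathfrak T(O_1,O_2)$ be the von Neumann algebra generated by the operators $v_1^*v_2$ with $v_i\in X(O_i)$.

**Lemma 4.** *If $O_1\cup O_2$ is spacelike to $O_3\cup O_4$, then $\mathfrak T(O_1,O_2)$ and $\mathfrak T(O_3,O_4)$ commute.*

*Proof.* Choose unitaries $v_i\in X(O_i)$, with endomorphisms $\rho_i$. Put $u=v_1^*v_2$ and $u'=v_3^*v_4$. Applying (D1) to the pairs $(u,u')$, $(1_{\rho_2},u')$ and $(1_{\rho_4},u)$ gives
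$$u\rho_2(u')=u'\rho_4(u),\qquad\rho_2(u')=u',\qquad\rho_4(u)=u.$$
So $u$ and $u'$ commute.

The first algebra is generated by $u$, $\mathfrak A(O_1)$ and $\mathfrak A(O_2)$, and the second similarly. The remaining commutators vanish by locality and the definition of $X(O_i)$. ∎

The next estimate is a sum rule, in the spirit of the cluster theorem of [AHR].

**Lemma 5.** *Let $Y=Y^*\in B(\mathcal H_0)$. Suppose that $[Y,\alpha_{(t,\mathbf x)}(Y)]=0$ whenever $0\le t\le1$ and $\mathbf x$ lies outside a set $\Sigma\subset\mathbb R^3$ of finite volume. Then*
$$\|1_{(0,E]}(H)Y\Omega\|^2\le|\Sigma|\,E^2\|Y\|^2\qquad(0<E\le1).$$

*Proof.* Let $m$ be the energy-momentum spectral measure of $Y\Omega$. Then
$$\omega_0([Y,\alpha_{(t,\mathbf x)}(Y)])=2i\int\sin(p_0t+\mathbf p\cdot\mathbf x)\,dm(p).$$
Integrate over $t\in[0,1]$, and over $\mathbf x$ against the Gaussian $(E^2/4\pi)^{3/2}e^{-E^2|\mathbf x|^2/4}$. This gives
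$$\int\frac{1-\cos p_0}{p_0}\,e^{-|\mathbf p|^2/E^2}\,dm(p)\le(4\pi)^{-3/2}E^3|\Sigma|\,\|Y\|^2 .$$
The integrand is nonnegative. Since $|\mathbf p|\le p_0$ on the support of $m$, the integrand is at least $E/(6e)$ where $E/2<p_0\le E$. Hence
$$m\{E/2<p_0\le E\}\le\tfrac12|\Sigma|E^2\|Y\|^2 .$$
Summing this over $E,E/2,E/4,\dots$ proves the lemma. ∎

We have $\ker H=\mathbb C\Omega$. So for every Schwartz function $\hat g$ and all $L\ge1$, Lemma 5 gives
$$\|\hat g(LH)(Y-\omega_0(Y))\Omega\|\le C L^{-1}\|Y\|,\tag{6}$$
where $C$ depends only on $\hat g$ and an upper bound for $|\Sigma|$.

### 4.3 Moving a charge to infinity

Put $\mathfrak B(O)=\pi(\mathfrak A(O'))'$ and $b_x=U_\pi(x)bU_\pi(x)^*$.

**Proposition 6.** *For $b\in\mathfrak B(D_r)$, the weak limit $\mathcal E(b)=\lim_{R\to\infty}b_{Re_1}$ exists and lies in $\pi(\mathfrak A)'$. The map $\mathcal E$ is normal on $\mathfrak B(D_r)$. For $v,w\in X(D_r)$,*
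$$|\langle v\Omega,(b_{Re_1}-\mathcal E(b))w\Omega\rangle|\le\delta_r(R)\,\|v\|\|w\|\|b\|,\tag{7}$$
*where $\delta_r(R)\to0$ as $R\to\infty$, and $\delta_r$ does not depend on $\pi$.*

*Proof.* Let $b=b^*\in\mathfrak B(D_r)$ and $v\in X(D_r)$ have norm at most $1$. Put
$$Y_R=v^*b_{Re_1}v,\qquad F(R)=\omega_0(Y_R).$$

For a unitary $u\in X(D_r+Re_1)$ we have $Y_R=(v^*b_{Re_1}u)(v^*u)^*$. So $Y_R\in\mathfrak T(D_r,D_r+Re_1)$. By Lemma 4, $Y_R$ satisfies the hypothesis of Lemma 5, with $\Sigma$ the union of the three balls of radius $2r+2$ centred at $0$ and $\pm Re_1$. The volume of $\Sigma$ is bounded independently of $R$.

Let $\gamma$ be as in (T4), with support in $D_\kappa$. Take
$$L=2^n\ge2(r+2),\qquad Q=T_1(\gamma^L),\qquad R\ge(\kappa+2)L .$$
For $|\tau|\le L/2$, the operator $Q_\tau=e^{i\tau H}Qe^{-i\tau H}$ comes from an $(L/2)$-admissible form supported in $D_{(\kappa+1)L}$. Thus (4) applies to $Q_\tau$, and $\pi(e^{itQ_\tau})$ commutes with $b_{Re_1}$. For $|t|\le1$ we obtain
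$$F(R+t)=\langle v_{-te_1}\Omega,b_{Re_1}v_{-te_1}\Omega\rangle=\langle e^{itQ_\tau}\Omega,Y_Re^{itQ_\tau}\Omega\rangle .$$
Differentiate at $t=0$. Since $\langle Q\Omega,\Omega\rangle$ is real,
$$F'(R)=2\operatorname{Im}\langle e^{i\tau H}Q\Omega,(Y_R-\omega_0(Y_R))\Omega\rangle\qquad(|\tau|\le L/2).$$

We now average over times of order $L$, as in [Re]. Integrate in $\tau$ against $L^{-1}g(\tau/L)$, where $g\in C_c^\infty(-\frac12,\frac12)$ is real and has integral $1$. By (6),
$$|F'(R)|\le C_rL^{-1}\|Q\Omega\| .$$
So the variation of $F$ on $[(\kappa+2)2^n,(\kappa+2)2^{n+1}]$ is at most $C_r'\|T_1(\gamma^{2^n})\Omega\|$. These bounds are summable by (T4), and they are uniform in $\pi$, $v$ and $b$.

By polarization, the functionals $b\mapsto\langle v\Omega,b_{Re_1}w\Omega\rangle$ therefore converge in norm on $\mathfrak B(D_r)$, at a uniform rate. The vectors $v\Omega$ with $v\in\bigcup_rX(D_r)$ form a dense subspace of $\mathcal H_\pi$. So norm convergence holds for every pair of vectors.

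This gives the existence of $\mathcal E$, its normality, and (7). Finally, $b_{Re_1}$ commutes with any given local observable once $R$ is large. So $\mathcal E(b)\in\pi(\mathfrak A)'$. ∎

### 4.4 Finite statistics and complete reducibility

Fix a unitary $v\in X(D_1)$ and let $\rho=v^*\pi(\cdot)v$. The next argument is related to the appendix of [DHR3], but uses positivity of the energy only in the vacuum sector.

**Lemma 7.** *There is a completely positive left inverse $\phi$ of $\rho$ with $\phi(\varepsilon)\ne0$.*

*Proof.* Take a unit vector $\eta\in\mathcal H_\pi$, and put $\Psi_R=v_{Re_1}^*\eta\in\mathcal H_0$. Since $U(x)v_y^*=v_{x+y}^*U_\pi(x)$,
$$\langle\Psi_R,U(x)\Psi_R\rangle=\langle\eta,(vv_x^*)_{Re_1}U_\pi(x)\eta\rangle\longrightarrow G(x):=\langle\eta,\mathcal E(vv_x^*)U_\pi(x)\eta\rangle .$$
The function $G$ is continuous, because $\mathcal E$ is normal on each $\mathfrak B(D_r)$.

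By Lévy's continuity theorem, $G$ is the Fourier transform of a probability measure on the closed forward cone. It is thus the boundary value of a nonzero function analytic in the forward tube, and it cannot vanish on a nonempty open set. So there is an $x$, with $D_1+x$ spacelike to $D_1$, for which $\mathcal E(vv_x^*)\ne0$.

Choose $r$ and $w\in X(D_r)$ with $\|w\Omega\|=1$ and $\langle w\Omega,\mathcal E(vv_x^*)w\Omega\rangle\neq0$. Let $\phi$ be a pointwise weak limit point, as $R\to\infty$, of the completely positive maps
$$B\mapsto w_{-Re_1}^*\,vBv^*\,w_{-Re_1}.$$
For local $A$ and large $R$ we have $w_{-Re_1}^*\pi(A)=Aw_{-Re_1}^*$. Hence $\phi(\rho(A)B\rho(C))=A\phi(B)C$. In particular $\phi(1)$ is a scalar, namely $\|w\Omega\|^2=1$, and duality gives $\phi(\mathfrak A)\subset\mathfrak A$. So $\phi$ is a left inverse.

The unitary $z=v_x^*v$ transports $\rho$ to $D_1+x$, and
$$\omega_0(\phi(z))=\langle w\Omega,\mathcal E(vv_x^*)w\Omega\rangle\neq0 .$$
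By (D2), $z=\rho(z)\varepsilon$, so $\phi(z)=z\phi(\varepsilon)$. Hence $\phi(\varepsilon)\ne0$. ∎

If $\pi$ is irreducible, Lemma 7 and (D3) show that it has finite statistics.

For general $\pi$, the self-adjoint operator $\phi(\varepsilon)$ lies in $\rho(\mathfrak A)'$. Let $p\in\rho(\mathfrak A)'$ be a projection. Then $\phi(p)$ commutes with $\mathfrak A$, so it is a scalar. By (D2) and the Schwarz inequality,
$$\phi(p)=\phi(\varepsilon\rho(p)\varepsilon)\ge\phi(\varepsilon)\,p\,\phi(\varepsilon).$$
Therefore $\phi(p)\ge\|p\,\phi(\varepsilon)^2p\|$.

Choose $c>0$ such that the spectral projection $p_c$ of $\phi(\varepsilon)^2$ for $[c,\infty)$ is nonzero. Every nonzero projection $p\le p_c$ in $\rho(\mathfrak A)'$ has $\phi(p)\ge c$. So at most $1/c$ of them can be mutually orthogonal, and $\rho(\mathfrak A)'$ has a minimal projection.

Thus every DHR representation has an irreducible subrepresentation. Take a maximal orthogonal family of such subrepresentations. If its complement were nonzero, it would be DHR and would contain another one. So the complement is zero. Together with Lemma 3, this proves B(1).

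### 4.5 Countability

Fix $R$ with $\delta_1(R)\le\frac12$. For each sector, choose a representative $\pi$ and a unitary $v\in X(D_1)$. Define the unit vector
$$\Psi^\pi=v_{Re_1}^*v\Omega\in\mathcal H_0 .$$

Let $\pi,\pi'$ be inequivalent representatives, with unitaries $v,v'$. Apply Proposition 6 to $\pi\oplus\pi'$ and $b=vv'^*$. By construction, $U_{\pi\oplus\pi'}=U_\pi\oplus U_{\pi'}$. So $\mathcal E(b)$ intertwines $\pi'$ with $\pi$, and therefore vanishes. By (7),
$$|\langle\Psi^\pi,\Psi^{\pi'}\rangle|=|\langle v\Omega,b_{Re_1}v'\Omega\rangle|\le\tfrac12 .$$
The vectors $\Psi^\pi$ are thus at mutual distance at least $1$ in the separable space $\mathcal H_0$. There are at most countably many of them. This proves B(2). ∎

## References

CMP stands for *Communications in Mathematical Physics*.

* [AHR] H. Araki, K. Hepp, D. Ruelle, On the asymptotic behaviour of Wightman functions in space-like directions, Helv. Phys. Acta 35 (1962).
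* [BD] D. Buchholz, C. D'Antoni, Phase space properties of charged fields in theories of local observables, arXiv:hep-th/9410185.
* [BDL] D. Buchholz, C. D'Antoni, R. Longo, Nuclearity and thermal states in conformal field theory, CMP 270 (2007), arXiv:math-ph/0603083.
* [BF] D. Buchholz, K. Fredenhagen, Locality and the structure of particle states, CMP 84 (1982).
* [BGL] R. Brunetti, D. Guido, R. Longo, Modular structure and duality in conformal quantum field theory, CMP 156 (1993).
* [Ca] S. Carpi, The Virasoro algebra and sectors with infinite statistical dimension, Ann. Henri Poincaré 4 (2003).
* [CC] S. Carpi, R. Conti, Classification of subsystems for graded-local nets with trivial superselection structure, CMP 253 (2005), arXiv:math/0312033.
* [CDR] R. Conti, S. Doplicher, J. E. Roberts, Superselection theory for subsystems, CMP 218 (2001), arXiv:math/0001139.
* [DHR1] S. Doplicher, R. Haag, J. E. Roberts, Fields, observables and gauge transformations I, CMP 13 (1969).
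* [DHR2] S. Doplicher, R. Haag, J. E. Roberts, Local observables and particle statistics I, CMP 23 (1971).
* [DHR3] S. Doplicher, R. Haag, J. E. Roberts, Local observables and particle statistics II, CMP 35 (1974).
* [Do1] S. Doplicher, Local aspects of superselection rules, CMP 85 (1982).
* [Do2] S. Doplicher, The principle of locality. Effectiveness, fate and challenges, arXiv:0911.5136.
* [DP] S. Doplicher, G. Piacitelli, Any compact group is a gauge group, arXiv:hep-th/0204230.
* [DR1] S. Doplicher, J. E. Roberts, Fields, statistics and non-abelian gauge groups, CMP 28 (1972).
* [DR2] S. Doplicher, J. E. Roberts, Why there is a field algebra with a compact gauge group describing the superselection structure in particle physics, CMP 131 (1990).
* [Fr1] K. Fredenhagen, On the existence of antiparticles, CMP 79 (1981).
* [Fr2] K. Fredenhagen, Superselection sectors with infinite statistical dimension, in *Subfactors*, World Scientific (1994).
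* [Frö] J. Fröhlich, Application of commutator theorems to the integration of representations of Lie algebras and commutation relations, CMP 54 (1977).
* [Hi] P. D. Hislop, Conformal covariance, modular structure, and duality for local algebras in free massless quantum field theories, Ann. Phys. 185 (1988).
* [LMPR] R. Longo, V. Morinelli, F. Preta, K.-H. Rehren, Split property for free massless finite helicity fields, Ann. Henri Poincaré 20 (2019), arXiv:1806.04967.
* [LX] R. Longo, F. Xu, Topological sectors and a dichotomy in conformal field theory, CMP 251 (2004).
* [Re] M. Requardt, Symmetry conservation and integrals over local charge densities in quantum field theory, CMP 50 (1976).
* [Ru] G. Ruzzi, Essential properties of the vacuum sector for a theory of superselection sectors, Rev. Math. Phys. 15 (2003).
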